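# Optimal Node-Private and Node-Robust Tests for Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how well two random network models can be told apart by a test that protects the privacy of every node, resists the corruption of some nodes, or does both. Links are independent and otherwise arbitrary, so the networks may be sparse, weighted, heterogeneous and multilayer. For every pair of such models, one convex program gives the best attainable performance up to universal constants. This extends to networks the theory of Huber and of Canonne, Kamath, McMillan, Smith and Ullman for independent individuals. The optimal test collapses the layers into one weighted network and evaluates a log-determinant program on it, in polynomial time. The lower bound shows that every link can be assigned to one endpoint so that protecting only the assigned endpoints is, up to a constant, as costly as protecting both. With identically distributed links, node privacy at level $\varepsilon\ge n^{-1/2}$ costs no more than edge privacy, again up to a constant.

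## 1. Introduction

Data on who trades with, lends to, or communicates with whom reveal much about the agents involved, and are often reported by those same agents. This leads to two requirements on a statistical procedure. Under *node privacy*, its output must depend little on all the links of any one agent. Under *node robustness*, it must remain accurate when all the links of a few agents are falsified.

For samples of independent individuals, the cost of these requirements is understood in the most basic problem, the test of one distribution against another. Huber (1965) showed that censoring the likelihood ratio gives optimal robust tests. Canonne et al. (2019) showed that it also gives optimal private tests up to constants, for every pair of distributions. To our knowledge, the corresponding problem for networks has remained open. Existing results concern particular models, and they lose logarithmic factors even for the Erdős–Rényi graph.

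The difficulty is that each observation belongs to two agents. Consider the statistic $\sum_{i<j}X_{ij}$, where the $X_{ij}$ are nearly unbiased signs on the pairs of $n$ nodes. A typical node contributes about $\sqrt n$ to it, while a falsified node can contribute about $n$. If agents held disjoint data, we could censor each agent's total at $\sqrt n$. In a network this fails, because rewiring one node also moves the totals of the other $n-1$ nodes.

In this paper we solve the problem for all models with independent links. The test has two steps. The first replaces everything observed on a link, across all layers, by one score. The second feeds the network of scores to a nonlinear function that takes the place of their sum. No node can move this function by more than a constant, whatever the data. Yet its expected derivative with respect to *each* link is bounded away from zero, provided that the scores at each node have small total mean and variance.

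We prove three results. First, such a function exists and can be computed by convex optimization. Second, the advantage of the best node-private test has the order of an explicit convex program, which also gives the transportation distance between the two models in the rewiring metric. Third, the same program decides which combinations of privacy, corruption and error probability are attainable. Apart from the running time, the results extend to observations shared by any bounded number of agents.

Section 2 reviews earlier work, Section 3 sets out the model, and Section 4 constructs the test. The main results are in Section 5 and their applications in Section 6. Section 7 lists open directions. Appendix A proves the main results using two lemmata from Appendix B.

**Notation.** We write $M[f]=\int f\,dM$ and $[n]=\{1,\dots,n\}$. Total variation distance is $\mathrm{TV}$, and $\rho(P,Q)=\int\sqrt{dP\,dQ}$ is the Hellinger affinity. The vector of ones is $\iota$, the entrywise product is $\circ$, and $\preceq$ is the positive semidefinite order. The logistic function is $\ell(t)=1/(1+e^{-t})$. The relation $\asymp$ hides constants that depend only on the integer $k$ of Section 3.

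## 2. Related literature

The closest work is Canonne et al. (2019). For i.i.d. records, they express the best private advantage as a Wasserstein distance for a truncated Hamming metric, and they determine the sample complexity. We borrow their logistic decision rule and their separation of large and small likelihood ratios. Coupling lower bounds for private tests appear in Acharya et al. (2018). Recent developments for independent samples include Vallinayagam et al. (2026) and Jacobsen et al. (2026). Agents who hold several records, none of them shared, are studied by Qiao and Valiant (2018) and Levy et al. (2021). Ganesh et al. (2025) consider records attributed to several users.

Node-private algorithms based on Lipschitz extensions originate with Blocki et al. (2013), Chen and Zhou (2013) and Kasiviswanathan et al. (2013). For the density of an Erdős–Rényi graph, Borgs et al. (2018) showed that the effective sensitivity of the edge count is $\sqrt n$ rather than $n$, up to a logarithm. Sealfon and Ullman (2019) gave an efficient private estimator, Acharya et al. (2022) a robust one, and Chen et al. (2024) an efficient estimator that is private, robust and optimal up to logarithms. Community recovery in block models is treated by Klopp and Zadik (2026) and Marchis et al. (2026). These papers address estimation within one family of models. Our results concern testing, hold for every pair of models with independent links, and lose no logarithm.

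Several of our tools have precedents. The lower bounds of Acharya et al. (2022) and Chen et al. (2024) pass through directed graphs in order to make the nodes independent. We show that an argument of this kind is always tight once the directions are chosen suitably. The choice adapts the rounding of fractional vertex covers (Hochbaum, 1982). Reweighting the entries of an adjacency matrix under a spectral constraint appears in Liu and Moitra (2022), and values of semidefinite programs serve as low-sensitivity scores in Hopkins et al. (2023). Our analysis of the statistic removes one node at a time, as in the cavity method (Talagrand, 2011), and replaces one link at a time, as in Lindeberg's method.

## 3. Model

There are $n$ nodes and a finite set $\mathcal E$ of links. Link $e$ has a nonempty set of endpoints $\partial e\subseteq[n]$, of size at most $k$. Different links may have the same endpoints. Let $\mathcal E_i=\{e:i\in\partial e\}$. On link $e$ we observe $X_e$, with values in a standard Borel space, and we test
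$$
X\sim P=\bigotimes_eP_e\qquad\text{against}\qquad X\sim Q=\bigotimes_eQ_e. \tag{3.1}
$$

An $m$-layer network has $k=2$ and one link for each pair of nodes. Then $X_e$ lists the weights of that pair in all layers and in both directions, with arbitrary dependence among them. The case $k=1$ describes users with disjoint data, and $k\ge3$ describes hypergraphs.

The *rewiring distance* $d(x,y)$ is the smallest size of a set of nodes that contains an endpoint of every link with $x_e\ne y_e$. A test is a measurable function $\phi$ with values in $[0,1]$, giving the probability of deciding for $Q$. It is *$\varepsilon$-private* if, whenever $d(x,y)\le1$,
$$
\phi(x)\le e^\varepsilon\phi(y),\qquad 1-\phi(x)\le e^\varepsilon\{1-\phi(y)\}.
$$
This implies $|\phi(x)-\phi(y)|\le\varepsilon d(x,y)$ for all $x,y$. Define
$$
\mathrm{Adv}_\varepsilon:=\sup_{\phi\ \varepsilon\text{-private}}\{\mathbb E_Q\phi-\mathbb E_P\phi\},\qquad
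W_\varepsilon:=\inf\mathbb E\min\{1,\varepsilon d(X,Y)\},
$$
where the infimum is over couplings of $P$ and $Q$.

An adversary with integer budget $s$ sees $X$ and replaces it by a possibly random $X'$ with $d(X,X')\le s$. We write $\mathrm{Err}_s(\phi)$ for the supremum of the error probability of $\phi$ over both hypotheses and all such adversaries.

An *orientation* $o$ selects an owner $o(e)\in\partial e$ for each link. Replacing every $\partial e$ by $\{o(e)\}$ gives a model in which nodes hold disjoint, independent blocks of data. We denote its distance by $d_o$ and its best advantage by $\mathrm{Adv}^o_\varepsilon$. Since $d\le d_o$, we have $\mathrm{Adv}_\varepsilon\le\mathrm{Adv}^o_\varepsilon$.

## 4. Testing

The test reduces the observation on each link to a score, aggregates the scores, and randomizes its decision.

**Scores.** Let $M_e=(P_e+Q_e)/2$, and define $h_e$ by
$$
P_e=(1-h_e)M_e,\qquad Q_e=(1+h_e)M_e.
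$$
Thus $|h_e|\le1$ and $M_e[h_e]=0$. A *score* for link $e$ is a measurable function $g_e$ with $|g_e|\le1$ and $g_eh_e\ge0$. Put
$$
\delta_e=M_e[g_eh_e],\qquad v_e=M_e[g_e^2],\qquad \delta=\sum_e\delta_e,\qquad v=\sum_ev_e .
$$
A family $g=(g_e)$ is *admissible* if $\sum_{e\in\mathcal E_i}(\delta_e+v_e)\le1$ for every node $i$. For $b>0$ define
$$
V(b):=\sup\{\delta:\ g\text{ admissible},\ v\le b\}. \tag{4.1}
$$
This is a convex program. Its Lagrangian, displayed in (B.2), is maximized by multiples of $h_e$ censored at $\pm1$, where the multiple depends on the endpoints of $e$. Rescaling the scores shows that $V(b)\le V(Kb)\le\sqrt K\,V(b)$ for $K\ge1$.

**Statistic.** We next define a function $F:\mathbb R^{\mathcal E}\to\mathbb R$.

Suppose first that $k\le2$. Give each link with one endpoint a new node as its second endpoint, and include these nodes in $n$. For $z\in\mathbb R^{\mathcal E}$, let $A=A(z)$ be the symmetric matrix with zero diagonal and entries $A_{ij}=\sum_{e:\partial e=\{i,j\}}z_e$. Let $\Omega$ be a symmetric matrix with unit diagonal, indexed by $\{0,1,\dots,n\}$, and put $B=(A_{ij}\Omega_{ij})_{i,j\in[n]}$. Call $\Omega$ *feasible* if $\Omega\succ0$ and $I-2B\succ0$. Define
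$$
J_A(\Omega):=\iota'(I-B)^{-1}\iota-\log\det(I-2B)-\log\det\Omega-\frac43\sum_{i=1}^n\Omega_{0i},
$$
$$
f(A):=\min_{\Omega\text{ feasible}}J_A(\Omega),\qquad F(z):=f(A(z)). \tag{4.2}
$$
The first term of $J_A$ responds to the sum of the scores. The matrix $\Omega$ lets the program discount a node at a bounded price. The two determinants keep the solution stable when a node is added.

For general $k$, let $R$ and $S$ be independent random subsets of $[n]$, each omitting every node independently with probability $\pi=1/(8k)$. Define
$$
\Theta_z(R):=\mathbb E_S\exp\Big(\sum_{e:\,\partial e\subseteq R\cap S}z_e\Big),\qquad F(z):=-\log\mathbb E_R\big[\Theta_z(R)^{-1}\big]. \tag{4.3}
$$
The inner arithmetic mean limits how far one node can lower $F$. The outer harmonic mean limits how far one node can raise it.

With the constants $\gamma$ and $L$ of Proposition 5.1 below, our statistic is
$$
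T(x):=F(z(x))/L,\qquad z_e(x):=\gamma\{g_e(x_e)-M_e[g_e]\}. \tag{4.4}
$$

**Decision.** Draw an artificial network $\widetilde X\sim P$, and decide for $Q$ with probability $\ell(\varepsilon\{T(x)-T(\widetilde X)-t\})$, where $t\ge0$ is a threshold. The resulting test is
$$
\phi_t(x):=\mathbb E\,\ell\big(\varepsilon\{T(x)-T(\widetilde X)-t\}\big). \tag{4.5}
$$

**Computation.** For finite outcome spaces, (4.1) is a convex quadratically constrained program with one variable per link and outcome. Any solution that attains half of its value suffices below.

For $k\le2$, Proposition 5.1 gives a deterministic approximation of $T$ to accuracy $\eta$ at a cost polynomial in $n$, $|\mathcal E|$ and $\log(1/\eta)$. Using it in (4.5), with $\varepsilon/(1+2\eta)$ in place of $\varepsilon$, preserves exact $\varepsilon$-privacy and changes $\phi_t$ by at most $\eta(1+n+t)$. Hence, given the scores and a draw from $P$, the test takes polynomially many arithmetic operations. We make no such claim for $k\ge3$.

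## 5. Theory

### 5.1 Assumptions

Only the following assumption is needed, and it is maintained throughout.

**Assumption 1** (Independent links). *The hypotheses have the product form (3.1), and every link has at most $k$ endpoints.*

The laws $P_e$ and $Q_e$ may vary freely with $e$ and need not be mutually absolutely continuous. There is no condition on degrees or sparsity. All statements hold in finite samples.

### 5.2 Stability of the statistic

**Definition 5.1.** A random vector $Z\in\mathbb R^{\mathcal E}$ is *$\gamma$-small* if its coordinates are independent, $|Z_e|\le2\gamma$ for all $e$, and for every node $i$,
$$
\sum_{e\in\mathcal E_i}|\mathbb EZ_e|\le3\gamma,\qquad\sum_{e\in\mathcal E_i}\mathbb EZ_e^2\le6\gamma^2 .
$$

**Proposition 5.1** (Bounded influence and positive slope). *Let $F$ be given by (4.2) if $k\le2$, or by (4.3) for any $k$. Then $F$ is smooth, and there are $L\ge1$ and $\gamma\in(0,1/12]$, depending only on $k$, such that:*

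*(i) $|F(z)-F(z')|\le L$ whenever $z$ and $z'$ agree outside some $\mathcal E_i$;*

*(ii) $|\partial_eF(z)|\le L$ for all $e$ and $z$;*

*(iii) $\mathbb E\,\partial_eF(Z)\ge1/4$ for every link $e$ and every $\gamma$-small $Z$.*

*Moreover, $f(A)$ can be computed to accuracy $\eta$ with a number of arithmetic operations polynomial in $n$, $\log(2+\max|A_{ij}|)$ and $\log(1/\eta)$.*

By part (i), $|T(x)-T(y)|\le d(x,y)$. Since $\log\ell$ and $\log(1-\ell)$ are 1-Lipschitz, the test (4.5) is $\varepsilon$-private. Part (iii) holds for each link separately. This is what allows arbitrary heterogeneity, because the difference between $P$ and $Q$ may be concentrated on any set of links.

### 5.3 Optimality of the test

We begin with privacy alone.

**Theorem 5.1** (Optimal node-private advantage). *There is $c>0$, depending only on $k$, such that for all $P$, $Q$ and $\varepsilon\in(0,1]$, with $V_\varepsilon:=\min\{1,\varepsilon V(\varepsilon^{-2})\}$:*

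*(i)* $\quad cV_\varepsilon\le\mathrm{Adv}_\varepsilon\le\min_o\mathrm{Adv}^o_\varepsilon\le38k\,V_\varepsilon$;

*(ii)* $\quad\mathrm{Adv}_\varepsilon\le W_\varepsilon\le38k\,V_\varepsilon$.

*The lower bound is attained by the test $\phi_0$ of (4.5), with suitable scores.*

The next result adds corruption and a prescribed error probability.

**Theorem 5.2** (Privacy, corruption and confidence). *There are $c,C>0$, depending only on $k$, with the following property. Let $\varepsilon\in(0,1]$, $u\ge3$, let $s\ge0$ be an integer, and put $r=s+u/\varepsilon$.*

*(i) If $V(r^2/u)\ge Cr$, then the $\varepsilon$-private test $\phi_{9r}$ of (4.5), with suitable scores, has $\mathrm{Err}_s(\phi_{9r})\le e^{-u}$.*

*(ii) If $V(r^2/u)\le cr$, then every $\varepsilon$-private test $\phi$ has $\mathrm{Err}_s(\phi)>e^{-u}$.*

*(iii) If $V(r^2/u)\le cr$ and $u/\varepsilon\le3s$, then every test $\phi$, private or not, has $\mathrm{Err}_s(\phi)>e^{-u}$.*

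We make four comments on these theorems.

First, Theorem 5.1(i) identifies the only obstruction to node-private testing. Every orientation gives an easier problem with independent individuals, and the hardest of these problems is within a constant of the network problem.

Second, setting $\varepsilon=1$ and $u=3$ in Theorem 5.2 solves the purely robust problem. For $s\ge1$, a reliable test that withstands $s$ corrupted nodes exists when $V(s^2)/s$ exceeds a large constant. None exists when this ratio is below a small constant.

Third, letting $\varepsilon\to0$ in Theorem 5.1 gives $\inf\mathbb E\,d(X,Y)\asymp V(\infty)$, where the infimum is over couplings of $P$ and $Q$. When both laws are point masses, this is the familiar comparison between the vertex cover number and the fractional matching number of the graph of disagreements. The theorem extends that comparison to random graphs.

Fourth, Theorem 5.1 covers approximate $(\varepsilon,\eta)$-privacy with $\varepsilon+\eta\le1$, upon replacing $\varepsilon$ by $\varepsilon+\eta$. Indeed, such tests are $(\varepsilon+\eta)$-Lipschitz, which is all that the upper bound uses. Conversely, pure privacy at level $\varepsilon+\eta$ implies $(\varepsilon,\eta)$-privacy.

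## 6. Applications

**Homogeneous networks.** Suppose that there is one link for each pair of $n\ge2$ nodes, with laws $P_e=P_0$ and $Q_e=Q_0$. Write $\mathrm{TV}_a$ for the total variation distance between $\lceil a\rceil$ independent draws from $P_0$ and as many from $Q_0$. *Edge privacy* protects one link at a time, and corresponds to the model in which each link has its own single endpoint.

**Corollary 6.1.** *For all $P_0$, $Q_0$ and $\varepsilon\in(0,1]$,*
$$
\mathrm{Adv}_\varepsilon\asymp\begin{cases}\min\{1,\ \varepsilon n\,\mathrm{TV}_n\},&\varepsilon\le n^{-1/2},\\ \min\{1,\ \varepsilon^{-1}\mathrm{TV}_{\varepsilon^2n^2}\},&\varepsilon\ge n^{-1/2}.\end{cases}
$$
*In the second range, the best advantage under edge privacy has the same order. The threshold $n^{-1/2}$ cannot be lowered in this last statement.*

The constants do not depend on the number of layers, their sparsity, or the dependence among them.

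**Heterogeneous networks.** The program simplifies when no link owes its information to rare outcomes. Let $\theta_e=\mathrm{TV}(P_e,Q_e)=M_e[|h_e|]$, and define
$$
U(b):=\max\Big\{\sum_e\theta_ea_e:\ a_e\ge0,\ \ \sum_{e\in\mathcal E_i}(a_e^2+\theta_ea_e)\le1\text{ for all }i,\ \ \sum_ea_e^2\le b\Big\}.
$$

**Corollary 6.2.** *If $M_e[h_e^2]\le K^2\theta_e^2$ for all $e$ and some $K\ge1$, then $U(b)\le V(b)\le KU(b)$.*

The condition holds with bounded $K$ for binary links whose probabilities stay away from 0 and 1. It also holds for $m$-layer Gaussian weights with $P_e=\mathcal N(0,I_m)$ and $Q_e=\mathcal N(\mu_e,I_m)$, for which $\theta_e\asymp\min\{1,\|\mu_e\|\}$.

For example, let $\theta_e=\theta$ on the links between two disjoint groups of sizes $n_1\le n_2$, and let $\theta_e=0$ elsewhere. By symmetry,
$$
U(b)\asymp\min\big\{n_1,\ \theta n_1\sqrt{n_2},\ \theta\sqrt{bn_1n_2}\big\}.
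$$
Up to constants, the requirements of Theorem 5.2 can therefore be met exactly when
$$
n_1\gtrsim s+\frac u\varepsilon\qquad\text{and}\qquad\theta\gtrsim\sqrt{\frac u{n_1n_2}}+\frac{s+u/\varepsilon}{n_1\sqrt{n_2}} .
$$

**Model selection.** Consider product laws $P^1,\dots,P^H$ on the same links. With $r$ and $C$ as in Theorem 5.2, call two of them *separated* if their program satisfies $V(r^2/u)\ge Cr$.

**Corollary 6.3.** *Let $u\ge\max\{3,\log(2H)\}$. There is an $\varepsilon$-private selection rule with the following property. If the data come from some $P^j$ and at most $s$ nodes are corrupted, then the rule selects a model separated from $P^j$ with probability at most $e^{-u}$.*

## 7. Conclusions

We have characterized, up to constants, the best node-private and node-robust tests between any two network models with independent links. For ordinary and multilayer networks, a polynomial-time statistic attains the optimum.

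Three questions remain outside our results. First, we have not optimized the constants, so there is no exact least favorable pair of the kind found by Huber. Second, the statistic (4.3) for hypergraphs involves exponentially many terms. Third, unobserved node characteristics make the links dependent, so such models are covered only when the characteristics are fixed and known.

## Appendix A. Proofs of the main results

### A.1 Proof of Proposition 5.1 for the function (4.2)

In this proof $C$ denotes absolute constants. Adding the auxiliary endpoints preserves $\gamma$-smallness, since each new node has one link.

*Step 1: the gradient.* The feasible set is bounded, convex and relatively open, and it contains $I$. On it, $I-B\succ I/2$. The first three terms of $J_A$ are convex and nonnegative; for the determinants, nonnegativity is Hadamard's inequality. The function $J_A$ tends to infinity at the boundary, and its Hessian is positive definite because of $-\log\det\Omega$.

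Hence the minimizer is unique and interior. By the implicit function theorem it is smooth in $A$. Put $q=(I-B)^{-1}\iota$ and $G=(I-2B)^{-1}$, evaluated at the minimizer. For $\partial e=\{i,j\}$, the envelope theorem gives
$$
\partial_eF=\Omega_{ij}(2q_iq_j+4G_{ij}). \tag{A.1}
$$

*Step 2: removing a node.* Fix a node $i$ and a feasible $\Omega$. Let $A^-$, $B^-$ and $\Omega^-$ be obtained by deleting row and column $i$. Let $a$ and $w$ be the $i$-th columns of $A$ and $\Omega$ without their diagonal entries, so that $w_0=\Omega_{0i}$. Set
$$
\beta=(a_jw_j)_{j\in[n]\setminus\{i\}},\qquad\bar q=(I-B^-)^{-1}\iota,\qquad\bar G=(I-2B^-)^{-1},
$$
$$
\sigma_1=1-\beta'(I-B^-)^{-1}\beta,\qquad\sigma_2=1-4\beta'\bar G\beta,\qquad\sigma_3=1-w'(\Omega^-)^{-1}w .
$$
Given a feasible $\Omega^-$, the matrix $\Omega$ is feasible exactly when $\sigma_2,\sigma_3>0$. Since $(I-B^-)^{-1}\preceq2\bar G$, we have $(1+\sigma_2)/2\le\sigma_1\le1$. The Schur complement formulas give
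$$
J_A(\Omega)=J_{A^-}(\Omega^-)+\Gamma(w),\qquad\Gamma(w):=\frac{(1+\beta'\bar q)^2}{\sigma_1}-\log\sigma_2-\log\sigma_3-\frac43w_0, \tag{A.2}
$$
and
$$
q_i=\frac{1+\beta'\bar q}{\sigma_1},\qquad G_{ii}=\frac1{\sigma_2},\qquad G_{ij}=\frac{2(\bar G\beta)_j}{\sigma_2}\quad(j\ne i). \tag{A.3}
$$

We have $\Gamma\ge-4/3$. The choice $w=0$ is always feasible and gives $\Gamma(0)=1$. Therefore
$$
-4/3\le f(A)-f(A^-)\le1. \tag{A.4}
$$
The matrix $A^-$ does not depend on the links at $i$, so (A.4) proves (i).

From now on $\Omega$ is the minimizer. Its column $w$ minimizes $\Gamma$ for the given $\Omega^-$, so $\Gamma(w)\le1$. Each of the three nonnegative terms of $\Gamma$ is thus at most $7/3$. By (A.3), for every matrix $A$ and every node $i$,
$$
q_i^2\le14/3,\qquad G_{ii}\le e^{7/3}. \tag{A.5}
$$
As $G\succ0$, all its entries are bounded, and (A.1) proves (ii).

*Step 3: comparison with the reduced problem.* Let $\Omega^c$, $B^c$, $q^c$ and $G^c$ correspond to the minimizer of $J_{A^-}$. They depend only on $A^-$. By (A.2) and (A.4),
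$$
J_{A^-}(\Omega^-)-J_{A^-}(\Omega^c)\le7/3 .
$$
The derivative of $J_{A^-}$ vanishes at $\Omega^c$. The left side is therefore the sum of the first-order Taylor remainders of its three nonlinear terms, namely
$$
(\bar q-q^c)'(I-B^-)(\bar q-q^c)+D(I-2B^-,I-2B^c)+D(\Omega^-,\Omega^c).
$$
Here $D(N_1,N_2)$ is the sum of $\mu-1-\log\mu$ over the eigenvalues $\mu$ of $N_2^{-1}N_1$. All summands are nonnegative, so all these eigenvalues lie in $[1/C,C]$. Consequently
$$
\|\bar q-q^c\|\le C,\qquad\bar G\preceq CG^c,\qquad\Omega^-\preceq C\Omega^c. \tag{A.6}
$$

Restricting $\Omega^c$ to the indices in $[n]\setminus\{i\}$, define $\omega_i\ge0$ by
$$
\omega_i^2:=a'\big\{I+(q^cq^{c\prime})\circ\Omega^c+G^c\circ\Omega^c\big\}a .
$$
The three matrices in braces are positive semidefinite. By (A.5) applied to $A^-$, their entries are bounded by $C$.

Keep $\Omega^-$ fixed, and consider *any* vector $w$ with $\sigma_3>0$. Then $ww'\preceq\Omega^-\preceq C\Omega^c$. By (A.6) and the Schur product theorem,
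$$
\beta'\bar G\beta\le C\,a'(G^c\circ ww')a\le C\omega_i^2,\qquad(\beta'q^c)^2=a'\{(q^cq^{c\prime})\circ ww'\}a\le C\omega_i^2 .
$$
Also $\|\beta\|\le\|a\|\le\omega_i$. Using (A.6) once more, we obtain
$$
\beta'\bar G\beta\le C\omega_i^2,\qquad|\beta'\bar q|\le C\omega_i. \tag{A.7}
$$

*Step 4: the optimal column.* Suppose that $\omega_i\le\omega_*$, a small absolute constant. By (A.7), every $w$ with $\sigma_3>0$ has $\sigma_2\ge1/2$ and is feasible. Moreover,
$$
|\Gamma(w)-1-\Gamma_0(w)|\le C\omega_i,\qquad\Gamma_0(w):=-\log\sigma_3-\tfrac43w_0 .
$$
Thus the optimal column minimizes $\Gamma_0$ up to $C\omega_i$.

Write $w=w_0\Omega^-_{\cdot0}+\xi$, where $\Omega^-_{\cdot 0}$ is column $0$ of $\Omega^-$. Then $\xi_0=0$. With $\nu=\xi'(\Omega^-)^{-1}\xi$, we have $\sigma_3=1-w_0^2-\nu$. The Cauchy–Schwarz inequality gives $\xi_j^2\le\nu$ for all $j$.

The function $\psi(t)=-\log(1-t^2)-4t/3$ satisfies $\psi'(1/2)=0$ and $\psi''\ge2$. Hence
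$$
\Gamma_0(w)\ge\psi(w_0)+\nu\ge\psi(1/2)+(w_0-1/2)^2+\nu ,
$$
and the value $\psi(1/2)$ is attained at $w=\Omega^-_{\cdot0}/2$. At the optimum, therefore, $(w_0-1/2)^2+\nu\le C\omega_i$. For $j\in[n]\setminus\{i\}$, this gives
$$
|\Omega_{0i}-1/2|+|\Omega_{ij}-\Omega_{0i}\Omega_{0j}|\le C\sqrt{\omega_i}.
$$
Furthermore $(\bar G\beta)_j^2\le\bar G_{jj}\,\beta'\bar G\beta\le C\omega_i^2$. By (A.3) and (A.7), it follows that $|q_i-1|+|G_{ij}|\le C\omega_i$.

Apply these bounds at both endpoints of $e$ and substitute them in (A.1). We get
$$
|\partial_eF-1/2|\le C(\sqrt{\omega_i}+\sqrt{\omega_j}). \tag{A.8}
$$
If $\omega_i$ or $\omega_j$ exceeds $\omega_*$, then (A.8) follows from (ii) after enlarging $C$. So (A.8) holds for every $z$.

*Step 5: expectation.* Let $A=A(Z)$, where $Z$ is $\gamma$-small. The entries of $a$ are independent of each other and of $A^-$. Conditioning on $A^-$ gives
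$$
\mathbb E\omega_i^2\le C\Big\{\sum_j\operatorname{Var}(a_j)+\Big(\sum_j|\mathbb Ea_j|\Big)^2\Big\}\le15C\gamma^2 .
$$
By (A.8) and Jensen's inequality, $\mathbb E\,\partial_eF(Z)\ge1/2-C\sqrt\gamma$. A small absolute $\gamma$ gives (iii).

*Step 6: computation.* The feasible set lies in the Frobenius ball of radius $n+1$ around $I$. It contains the ball $\mathcal B$ of unit-diagonal matrices of radius $1/\{4(1+\max|A_{ij}|)\}$ around $I$, and $J_A-f(A)\le Cn$ on $\mathcal B$.

Shrink $\mathcal B$ toward the minimizer by the factor $\eta/(Cn)$. By convexity, the resulting ball consists of $\eta$-optimal points. Feasibility, separating hyperplanes, values and gradients are all obtained by linear algebra. The volume argument for the ellipsoid method (Grötschel et al., 1988) now gives the stated bound. ∎

### A.2 Proof of Proposition 5.1 for the function (4.3)

Let $\mu_z$ be the law of $(R,S)$ whose density with respect to their original law is proportional to
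$$
\Theta_z(R)^{-2}\exp\Big(\sum_{\partial e\subseteq R\cap S}z_e\Big).
$$
Differentiating (4.3) gives $\partial_eF(z)=\mu_z(\partial e\subseteq R\cap S)\in[0,1]$. This proves (ii).

Fix $i$, and let $z^0$ be $z$ with the coordinates in $\mathcal E_i$ set to zero. Write $\langle\cdot\rangle$ for expectation under $\mu_{z^0}$. Under this law, the events $i\notin R$ and $i\notin S$ each have probability $\pi$. They are independent of each other and of all other memberships. Put
$$
Y=\sum_{e\in\mathcal E_i:\ \partial e\subseteq R\cap S}z_e,\qquad\zeta=\frac{\Theta_z(R)}{\Theta_{z^0}(R)}=\langle e^Y\mid R\rangle,\qquad D=\langle\zeta^{-1}\rangle .
$$
Then $F(z)-F(z^0)=-\log D$ and $d\mu_z/d\mu_{z^0}=\zeta^{-2}e^Y/D$.

We have $Y=0$ unless $i\in R\cap S$. Thus $\zeta\ge\pi$ always, and $\zeta=1$ when $i\notin R$. It follows that $\pi\le D\le1/\pi$, which proves (i) with $L=2\log(8k)$.

The same facts and Jensen's inequality give
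$$
\mu_z(i\notin R\cap S)\le\frac{\pi+\pi\langle\zeta^{-2}\rangle}{D}\le\pi\langle e^Y\rangle\big(1+\langle e^{-2Y}\rangle\big).
$$
Now let $z=Z$ be $\gamma$-small with $\gamma=1/12$, and condition on the coordinates outside $\mathcal E_i$. Both $\langle e^Y\rangle$ and $\langle e^Y\rangle\langle e^{-2Y}\rangle$ are then averages, with fixed weights, of variables $\exp(\sum_{e\in\mathcal E_i}c_eZ_e)$ with $|c_e|\le2$.

Since $e^t\le1+t+t^2$ for $|t|\le1$, each such variable has mean at most $\exp(6\gamma+24\gamma^2)<2$. Hence $\mathbb E\mu_Z(i\notin R\cap S)\le4\pi$. A union bound over the endpoints of $e$ gives $\mathbb E\,\partial_eF(Z)\ge1-4k\pi=1/2$, proving (iii). ∎

### A.3 Proof of Theorem 5.1

Write $V=V(\varepsilon^{-2})$.

*Lower bound.* We may assume that $V>0$. Let $\kappa=1/(16L)$. Take admissible scores with $v\le\varepsilon^{-2}$ and $\delta\ge V/2$, and scale them down so that
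$$
|g_e|\le\kappa,\qquad v\le\kappa^2/\varepsilon^2,\qquad\varepsilon\delta=\kappa V_\varepsilon/2 .
$$
Apply Lemma B.1(i) to $\Phi(z)=\mathbb E\,\ell(\varepsilon\{F(z)/L-T(\widetilde X)\})$. Let $Z$ be one of the vectors $Z^{e,x,t}$ in that lemma, independent of $\widetilde X$, and put $\Delta=F(Z)/L-T(\widetilde X)$.

The vector $Z$ differs from the vector $z(X)$ of a hybrid law in only one coordinate, and by at most $\kappa$. Proposition 5.1(ii) and Lemma B.1(ii)–(iii) therefore give
$$
\mathbb E|\Delta|\le\kappa+\delta+2\sqrt v\le4\kappa/\varepsilon .
$$
Since $\ell'(0)=1/4$ and $|\ell''|\le1/8$, Proposition 5.1(ii)–(iii) yields
$$
\mathbb E\,\partial_e\Phi(Z)=\frac\varepsilon L\,\mathbb E\big[\ell'(\varepsilon\Delta)\,\partial_eF(Z)\big]\ge\frac\varepsilon L\Big(\frac1{16}-\frac{L\varepsilon\,\mathbb E|\Delta|}8\Big)\ge\frac\varepsilon{32L}.
$$
Because $g_eh_e\ge0$, (B.1) shows that $\phi_0$ has advantage at least $\gamma\varepsilon\delta/(16L)=\gamma\kappa V_\varepsilon/(32L)$.

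*Upper bounds.* If $\varepsilon V>1/32$, then $38kV_\varepsilon>1$ and the upper bounds are trivial. Otherwise $V\le\varepsilon^{-2}/32$, and Lemma B.2 applies with $b=\varepsilon^{-2}$. Since $\mathrm{TV}\le\sqrt{1-\rho^2}$, it gives $\mathrm{TV}(P^\circ,Q^\circ)\le\sqrt{32}\,\varepsilon V$.

A test that is $\varepsilon$-private for the orientation $o$ of that lemma is $\varepsilon$-Lipschitz for $d_o$. Passing from $P$ to $P^\circ$, then to $Q^\circ$, then to $Q$, we bound its advantage by
$$
32k\varepsilon V+\sqrt{32}\,\varepsilon V\le38k\varepsilon V .
$$
Gluing the couplings of Lemma B.2 to a maximal coupling of $P^\circ$ and $Q^\circ$ gives the same bound for $W_\varepsilon$. Finally, $\mathrm{Adv}_\varepsilon\le W_\varepsilon$, because a private test satisfies $|\phi(x)-\phi(y)|\le\min\{1,\varepsilon d(x,y)\}$. ∎

### A.4 Proof of Theorem 5.2

Note that $r\ge s$, $r\ge u$ and $\varepsilon r\ge u$.

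For part (i), let $C=72L/\gamma$, and take admissible scores with $v\le r^2/u$ and $\delta\ge Cr/2$. Apply Lemma B.1(ii), and Lemma B.1(iii) with $\vartheta=\pm u/r$. Under either hypothesis and for either sign, we obtain
$$
\mathbb E_QT-\mathbb E_PT\ge18r,\qquad\Pr\{\pm(T-\mathbb ET)\ge3r\}\le e^{-2u}. \tag{A.9}
$$
Corruption moves $T$ by at most $s\le r$. Outside an event of probability $2e^{-2u}$, the difference $T(X')-T(\widetilde X)$ is therefore at most $7r$ under $P$ and at least $11r$ under $Q$. Since $\ell(-2\varepsilon r)\le e^{-2u}$, each error probability of $\phi_{9r}$ is at most $3e^{-2u}\le e^{-u}$.

For part (ii), let $c=1/(128e^5k)$ and $b=r^2/u$. Then $V(b)\le cr\le b/32$, so Lemma B.2 applies. The variable $N=d_o(X,X^\circ)$ is a sum of independent Bernoulli variables and has mean at most $r/(4e^5)$. Thus $\mathbb Ee^{5N}\le e^{r/4}$, and
$$
\Pr(N>r/4)\le e^{-r}\le e^{-u}.
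$$

Obtain $X'$ from $X$ by copying from $X^\circ$ the blocks of the first $\min\{s,N\}$ owners at which the two differ. This is an allowed corruption. On the event $N\le r/4$,
$$
d(X',X^\circ)\le(N-s)_+\le(r-s)/4=u/(4\varepsilon).
$$
Suppose that $\phi$ is $\varepsilon$-private and $\mathrm{Err}_s(\phi)\le e^{-u}$. Then
$$
\mathbb E_{P^\circ}\phi\le e^{u/4}\,\mathbb E\phi(X')+e^{-u}\le2e^{-3u/4}.
$$
In the same way, $\mathbb E_{Q^\circ}(1-\phi)\le2e^{-3u/4}$.

The sum of these two errors is at least $1-\mathrm{TV}(P^\circ,Q^\circ)\ge\rho(P^\circ,Q^\circ)^2/2$. By Lemma B.2, this is at least $e^{-32c^2u}/2\ge e^{-u/50}/2$. Hence $e^{0.73u}\le8$, which is false for $u\ge3$.

For part (iii), the condition $u/\varepsilon\le3s$ gives $r/4\le s$. Then $X'=X^\circ$ on the event $N\le r/4$, and the preceding argument does not use privacy. ∎

### A.5 Proofs of the corollaries

*Corollary 6.1.* Let $M$ and $h$ correspond to $P_0$ and $Q_0$. Let $\Psi(a)$ be the supremum of $M[gh]$ over scores with $M[g^2]\le1/a$. By rescaling $g$, changing $a$ by a constant factor changes $\Psi(a)$ by at most a constant factor.

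In each of the three models below, the symmetries act transitively on the links. By convexity, we may therefore use a common score in (4.1).

For the network, put $a=\max\{n,\varepsilon^2n^2\}$. The constraints are
$$
(n-1)M[gh+g^2]\le1,\qquad\binom n2M[g^2]\le\varepsilon^{-2}.
$$
Thus $V(\varepsilon^{-2})\asymp\min\{n,n^2\Psi(a)\}$, and Theorem 5.1 gives
$$
\mathrm{Adv}_\varepsilon\asymp\min\{1,\varepsilon n,\varepsilon n^2\Psi(a)\}. \tag{A.10}
$$

For one node holding $\lceil a\rceil$ links, we have $V(1)\asymp\min\{1,a\Psi(a)\}$. Also $\mathrm{Adv}_1\asymp\mathrm{TV}_a$, since every test with values in $[1/3,2/3]$ is 1-private. Theorem 5.1 then gives $\mathrm{TV}_a\asymp\min\{1,a\Psi(a)\}$. Substituting in (A.10) proves the formula; in the second range we use $\varepsilon n\ge1$ and $\varepsilon^{-1}\ge1$.

Under edge privacy, halving any score makes the node constraints hold. The best advantage is thus of order $\min\{1,\varepsilon n^2\Psi(\varepsilon^2n^2)\}$. This agrees with (A.10) when $\varepsilon\ge n^{-1/2}$.

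Finally, take Bernoulli links with probabilities $(1\mp1/n)/2$. Then $\Psi(a)=1/(n\sqrt a)$ for $a\ge1$. For $1/n\le\varepsilon\le n^{-1/2}$, the edge-private advantage is of order 1, while the node-private advantage is of order $\varepsilon\sqrt n$. ∎

*Corollary 6.2.* If $(a_e)$ is feasible for $U(b)$, then $g_e=a_e\operatorname{sign}(h_e)$ is feasible for $V(b)$, with the same value. Conversely, given feasible scores, put $a_e=\delta_e/(K\theta_e)$, with $a_e=0$ when $\theta_e=0$. The Cauchy–Schwarz inequality gives $a_e^2\le v_e$, and $\theta_ea_e=\delta_e/K$. Hence $(a_e)$ is feasible and has value $\delta/K$. ∎

*Corollary 6.3.* For each separated pair $j<l$, take the statistic $T$ from the proof of Theorem 5.2(i), with $P=P^j$ and $Q=P^l$. Subtract the midpoint of its two means and call the result $T_{jl}$. Set $T_{lj}=-T_{jl}$.

Let $S_j$ be the maximum of zero and of $T_{jl}$ over all $l$ separated from $j$. Each $S_j$ is 1-Lipschitz for $d$. Select $j$ with probability proportional to $e^{-\varepsilon S_j/2}$. This is the exponential mechanism of McSherry and Talwar (2007), and it is $\varepsilon$-private.

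Suppose that $P^j$ is true. By (A.9), with probability at least $1-He^{-2u}$, the corrupted data satisfy $T_{jl}\le-5r$ for all $l$ separated from $j$. Then $S_j=0$ and $S_l\ge5r$ for all such $l$. The total failure probability is at most $He^{-2u}+He^{-5u/2}\le e^{-u}$. ∎

## Appendix B. Auxiliary lemmata

Fix an order of the links. A *hybrid* is a product law that uses $Q_e$ on an initial segment of the links and $P_e$ on the rest. Both $P$ and $Q$ are hybrids.

For a link $e$, an outcome $x$ of that link and $t\in[0,1]$, define a random vector $Z^{e,x,t}$ with independent coordinates. Its coordinates before $e$ are those of $z(X)$ under $Q$, and its coordinates after $e$ are those of $z(X)$ under $P$. Its coordinate $e$ is the constant $\gamma\{tg_e(x)-M_e[g_e]\}$.

**Lemma B.1** (Drift and concentration). *Let $g$ be admissible.*

*(i) Every $Z^{e,x,t}$ is $\gamma$-small. For every continuously differentiable $\Phi$,*
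$$
\mathbb E_Q\Phi(z(X))-\mathbb E_P\Phi(z(X))=2\gamma\sum_e\int g_e(x)h_e(x)\int_0^1\mathbb E\,\partial_e\Phi(Z^{e,x,t})\,dt\,M_e(dx). \tag{B.1}
$$

*(ii) $\mathbb E_QT-\mathbb E_PT\ge\gamma\delta/(2L)$. The mean of $T$ under any hybrid is within $\delta$ of $\mathbb E_PT$.*

*(iii) Under any hybrid, $\operatorname{Var}(T)\le v$ and $\mathbb Ee^{\vartheta(T-\mathbb ET)}\le e^{\vartheta^2v}$ for $|\vartheta|\le1$.*

*Proof.* For part (i), the coordinate $z_e$ has mean $-\gamma\delta_e$ under $P_e$ and $\gamma\delta_e$ under $Q_e$. Since $P_e,Q_e\le2M_e$, its second moment is at most $2\gamma^2v_e$. Every coordinate, including the constant one, is at most $2\gamma$ in absolute value. Admissibility now gives $\gamma$-smallness.

To obtain (B.1), replace $P_e$ by $Q_e$ one link at a time, using $Q_e-P_e=2h_eM_e$. The contribution of link $e$ is
$$
2\int h_e(x)\,\mathbb E\Phi(Z^{e,x,1})\,M_e(dx).
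$$
The vector $Z^{e,x,0}$ does not depend on $x$, and $M_e[h_e]=0$. We may therefore subtract $\mathbb E\Phi(Z^{e,x,0})$ inside the integral. Integrating the derivative in $t$ gives (B.1).

Part (ii) follows from (B.1) and its partial sums, with $\Phi=F/L$, by Proposition 5.1(ii)–(iii).

For part (iii), reveal the links in order. Given the past, the martingale increment of $T$ at link $e$ is a centered 1-Lipschitz function of $z_e$, by Proposition 5.1(ii). It is thus bounded by $2\gamma\le1$, and its conditional variance is at most $\operatorname{Var}(z_e)\le v_e$. Summing gives the variance bound. The inequality $e^t\le1+t+t^2$ for $|t|\le1$ gives the exponential bound. ∎

**Lemma B.2** (Coupling along an orientation). *Let $b>0$ and $V=V(b)\le b/32$. There are an orientation $o$, product laws $P^\circ$ and $Q^\circ$, a coupling $(X,X^\circ)$ of $(P,P^\circ)$ and a coupling $(Y,Y^\circ)$ of $(Q,Q^\circ)$ such that:*

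*(i) each of $d_o(X,X^\circ)$ and $d_o(Y,Y^\circ)$ is a sum of independent Bernoulli variables, and their means add up to at most $32kV$;*

*(ii) $\rho(P^\circ,Q^\circ)\ge\exp(-16V^2/b)$.*

*Proof.* Program (4.1) maximizes a linear function over a convex set, subject to $n+1$ convex constraints that hold strictly at $g=0$. Its value is finite. Under these conditions, the Lagrangian dual has the same value and is attained (Luenberger, 1969, Section 8.6). Thus there are $\lambda_0,\dots,\lambda_n\ge0$ such that, with $\Lambda_e=\sum_{i\in\partial e}\lambda_i$,
$$
V=b\lambda_0+\sum_{i=1}^n\lambda_i+\sum_e\sup_{g_e}M_e\big[(1-\Lambda_e)g_eh_e-(\Lambda_e+\lambda_0)g_e^2\big]. \tag{B.2}
$$
All terms are nonnegative, so $\lambda_0\le V/b\le1/32$.

Let $o(e)$ be an endpoint of $e$ with the largest multiplier, so that $\Lambda_e\le k\lambda_{o(e)}$. Divide the nodes into three classes. Node $i$ is:

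- *heavy* if $k\lambda_i>1/32$;
- *medium* if $\lambda_0\le k\lambda_i\le1/32$;
- *light* if $k\lambda_i<\lambda_0$.

Consider a link whose owner is not heavy. Put $\tau_e=4(k\lambda_{o(e)}+\lambda_0)\le1/4$, and define
$$
g_e=\operatorname{sign}(h_e)\min\{1,|h_e|/\tau_e\},\qquad\alpha_e=M_e[g_eh_e].
$$
If $\tau_e=0$, take $g_e=\operatorname{sign}(h_e)$. Since $\tau_eg_e^2\le g_eh_e$, the term of $e$ in (B.2) is at least $(1-1/32-1/4)\alpha_e\ge\alpha_e/2$. Summing over these links,
$$
\alpha:=\sum\alpha_e\le2\Big(V-\sum_{i=1}^n\lambda_i\Big). \tag{B.3}
$$

For the same links, set
$$
\tilde h_e=h_e1\{|h_e|\le\tau_e\}-M_e\big[h_e1\{|h_e|\le\tau_e\}\big],\qquad P_e'=(1-\tilde h_e)M_e,\qquad Q_e'=(1+\tilde h_e)M_e .
$$
These are probability laws, because $|\tilde h_e|\le1/2$ and $M_e[\tilde h_e]=0$. Using $M_e[h_e]=0$, we find
$$
\mathrm{TV}(P_e,P_e')=\mathrm{TV}(Q_e,Q_e')\le M_e\big[|h_e|1\{|h_e|>\tau_e\}\big]\le\alpha_e. \tag{B.4}
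$$
Also $M_e[\tilde h_e^2]\le\tau_e\alpha_e$. Since $\sqrt{1-t}\ge e^{-t}$ on $[0,1/4]$, Jensen's inequality gives
$$
\rho(P_e',Q_e')=M_e\Big[\sqrt{1-\tilde h_e^2}\Big]\ge e^{-\tau_e\alpha_e}. \tag{B.5}
$$

Now define
$$
(P_e^\circ,Q_e^\circ)=\begin{cases}(P_e,P_e),&o(e)\text{ heavy},\\(P_e',P_e'),&o(e)\text{ medium},\\(P_e',Q_e'),&o(e)\text{ light}.\end{cases}
$$
Couple $P$ with $P^\circ$, and $Q$ with $Q^\circ$, by a maximal coupling of each owner's block, independently across owners. Both distances are then sums of independent Bernoulli variables.

Let $p_i$ be the sum of the two disagreement probabilities at owner $i$. When $i$ is not heavy, let $\alpha^{(i)}$ be the sum of $\alpha_e$ over the links it owns.

If $i$ is heavy, then $p_i\le1\le32k\lambda_i$. If $i$ is light, then $p_i\le2\alpha^{(i)}$ by (B.4).

If $i$ is medium, then $\tau_e\le8k\lambda_i$ on its block. Affinities multiply over products, and $\mathrm{TV}\le\sqrt{1-\rho^2}$. By (B.5), the total variation distance between $\bigotimes P_e'$ and $\bigotimes Q_e'$ on this block is therefore at most
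$$
\sqrt{16k\lambda_i\alpha^{(i)}}\le2k\lambda_i+2\alpha^{(i)} .
$$
Together with (B.4), this gives $p_i\le2k\lambda_i+4\alpha^{(i)}$.

Summing over the three classes and using (B.3),
$$
\sum_ip_i\le32k\sum_{i=1}^n\lambda_i+4\alpha\le32kV,
$$
which proves part (i).

The laws $P^\circ$ and $Q^\circ$ differ only on links with light owners, where $\tau_e\le8\lambda_0\le8V/b$. By (B.5) and (B.3), $\rho(P^\circ,Q^\circ)\ge\exp(-8\alpha V/b)\ge\exp(-16V^2/b)$. This proves part (ii). ∎
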